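\documentclass[11pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.3cm]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{example}[theorem]{Example}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\op}{o_{\p}}
\newcommand{\Op}{O_{\p}}
\newcommand{\dconv}{\xrightarrow{\ {\rm d}\ }}
\DeclareMathOperator{\cov}{Cov}
\DeclareMathOperator{\var}{Var}
\DeclareMathOperator{\spec}{spec}
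\DeclareMathOperator{\rep}{rep}

\begin{document}
\title[Non-backtracking spectrum near the Kesten--Stigum threshold]{Non-Backtracking Spectrum of Sparse Inhomogeneous Random Graphs near the Kesten--Stigum Threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the non-backtracking matrix of an inhomogeneous random graph on $n$ vertices with bounded expected degrees, whose mean matrix has finite rank and largest eigenvalue $\rho>1$. The Erd\H{o}s--R\'enyi graph and stochastic block models are special cases. We show that all eigenvalues, apart from the outliers generated by the mean, have modulus at most $\sqrt\rho+n^{-1/3}(\log n)^{O(1)}$. Everywhere above the Kesten--Stigum threshold, we prove that the outliers have joint Gaussian fluctuations of order $n^{-1/2}$, with an explicit covariance. Finally, we let the distance $\eps$ from the threshold vanish. As long as $\eps\ge n^{-1/3}(\log n)^{O(1)}$, the outlier persists, it is Gaussian at the scale $(n\eps)^{-1/2}$, and its eigenvector has squared overlap of order $\eps$ with the planted vector. The exponent $1/3$ is the one at which the fluctuations of the outlier reach the bulk.

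\par\bigskip\noindent
{\it MSC 2020:} 60B20, 05C80, 60F05.
\par\smallskip\noindent
{\it Keywords:} non-backtracking matrix, stochastic block model, outliers, Kesten--Stigum threshold, central limit theorem.
\end{abstract}

\section{Introduction}

A sufficiently strong low-rank perturbation of a random matrix pushes an eigenvalue out of the bulk. Since the work of Baik, Ben Arous and P\'ech\'e \cite{BBP}, this transition has been understood in great detail for dense matrices. It takes place in a window of width $n^{-1/3}$ \cite{Pec}, and for Wigner matrices the law of the outlier is known as soon as the distance from the threshold exceeds $n^{-1/3+o(1)}$ \cite{KY}.

In a random graph, the perturbation is the mean of the adjacency matrix. When the degrees diverge fast enough, the resulting outliers are asymptotically Gaussian. This goes back to \cite{FK} for dense graphs, and was proved for polylogarithmic degrees in \cite{EKYY} for the Erd\H{o}s--R\'enyi graph and in \cite{CCH} for inhomogeneous graphs. Hazra and Passuello \cite{HP} recently treated directed inhomogeneous graphs.

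When the expected degrees are bounded, the extreme eigenvalues of the adjacency matrix of an undirected graph are governed by the largest degrees, and the relevant operator is the non-backtracking matrix $B$ \cite{KMM}. Let $\rho$ be the largest eigenvalue of the mean matrix. For stochastic block models, Bordenave, Lelarge and Massouli\'e \cite{BLM} proved that each eigenvalue $\mu$ of the mean matrix with $\mu^2>\rho$ generates an eigenvalue $\mu+o(1)$ of $B$, and that all other eigenvalues have modulus at most $\sqrt\rho+o(1)$. The condition $\mu^2>\rho$ is the Kesten--Stigum threshold, which for two symmetric communities is also the threshold for community detection \cite{MNS15,Mas,MNS18}. The result was extended to degree-corrected models in \cite{GLM}, to weighted inhomogeneous graphs in \cite{SM}, and to non-uniform hypergraphs in \cite{FSZ}. McKenzie \cite{McK} showed that the radius $\sqrt\rho$ is attained in the Erd\H{o}s--R\'enyi case. The closely related Bethe--Hessian matrix of \cite{SKZ} was analysed at bounded degree in \cite{DM}.

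These results are laws of large numbers. The upper bounds rest on powers of $B$ of order $\log n$, which give an error of order $\log\log n/\log n$ on the radius of the bulk, and do not resolve the threshold on a finer scale. To our knowledge, the fluctuations of the outliers and the behaviour of the spectrum at polynomially small distance from the threshold have remained open, even for two symmetric communities. Bounded-degree results of comparable precision are available for random regular graphs \cite{HMY}, where the spectrum of $B$ is a function of the adjacency spectrum.

In this paper we answer these questions outside the critical window, for all finite-rank models with delocalized eigenvectors. First, we show that the bulk of $B$ is contained in the disk of radius $\sqrt\rho+n^{-1/3}(\log n)^{O(1)}$. Second, we prove a joint central limit theorem for the outliers. For block models, it gives asymptotically normal estimators of the parameters, at the rate $n^{-1/2}$, in the whole region above the threshold. Third, we follow the outliers and their eigenvectors down to distance $n^{-1/3}(\log n)^{O(1)}$ from the threshold.

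Our strategy is the one used for outliers in \cite{HP}, and earlier in \cite{EKYY,CCH}. One removes the mean, shows that the centered matrix has no spectrum in the region of interest, and reduces the outliers to a fixed-point equation for a matrix of bounded size. The fluctuations are then read from a series expansion. In those works the series is the Neumann series of the centered adjacency matrix. It converges by a norm bound, and only its linear term fluctuates at leading order. At bounded degree this series diverges. We apply the reduction to the Bethe--Hessian instead, and replace the series by a finite sum over non-backtracking walks with few cycles. This sum inverts the centered Bethe--Hessian up to an error that is controlled by a second moment computation. Paths of every length then contribute to the Gaussian limit.\\

\paragraph*{\bf Outline}
Section~\ref{sec:results} contains the model, the results, some examples and a discussion of the methods. Section~\ref{sec:bulk} constructs the approximate inverse and proves the bound on the bulk. Section~\ref{sec:outliers} deals with the outliers and their eigenvectors.\\

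\paragraph*{\bf Notation}
The eigenvalues $\lambda_i(B)$ are counted with algebraic multiplicity and ordered by decreasing modulus, with $\lambda_i(B)=0$ if $i$ exceeds the dimension. We write $\|\cdot\|$ for the Euclidean and operator norms, $\|\cdot\|_F$ for the Frobenius norm, $e_x$ for the coordinate vectors and $\one$ for the all-ones vector. Products of vectors, such as $\phi_i\phi_j$, are entrywise. Multisets of complex numbers of a given size are compared in the optimal matching distance. The letters $c,C$ denote positive constants that may depend on the model and change from line to line. We write $X\prec Y$ if $X\le(\log n)^{C_0}Y$ for all large $n$, where $C_0$ is an absolute constant. The symbols $\op,\Op$ have their usual meaning, and w.h.p.\ means with probability tending to one.

\section{Models and Results}\label{sec:results}

\subsection{Finite-rank model with bounded degrees}
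For each $n$, let $P$ be a symmetric $n\times n$ matrix with non-negative entries, of the form
\[
P=\sum_{i=1}^r\mu_i\,\phi_i\phi_i^t,\qquad \rho:=\mu_1\ge|\mu_2|\ge\dots\ge|\mu_r|,
\]
where $\phi_1,\dots,\phi_r\in\R^n$ are orthonormal. We set $\mu_i=0$ for $i>r$. The eigenvalues and the eigenvectors may depend on $n$.

\begin{assumption}\label{ass:main}
The rank $r$ is fixed, and there are constants $c,C>0$ such that $1+c\le\rho\le C$ and $|\phi_i(x)|\le C/\sqrt n$ for all $i\in[r]$ and $x\in[n]$.
\end{assumption}

In particular $P_{xy}\le C/n$. Each pair $\{x,y\}$ of distinct vertices is an edge independently with probability $P_{xy}$. We denote by $A$ the adjacency matrix and by $D$ the diagonal matrix of the degrees. The non-backtracking matrix $B$ is indexed by the oriented edges. Its entry at $((x,y),(y',z))$ equals $1$ if $y=y'$ and $z\ne x$, and $0$ otherwise. In all the statements, $\xi$ is a sufficiently large absolute constant.

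\subsubsection{Bulk}

\begin{theorem}[Radius of the bulk]\label{thm:bulk}
Under Assumption~\ref{ass:main}, w.h.p., for every $i\ge1$,
\[
\Big|\max\{|\lambda_i(B)|,\sqrt\rho\}-\max\{|\mu_i|,\sqrt\rho\}\Big|\le n^{-1/3}(\log n)^{\xi}.
\]
In particular, if $r_0$ is the number of indices with $\mu_i^2>\rho$, then w.h.p.\ $|\lambda_{r_0+1}(B)|\le\sqrt\rho+n^{-1/3}(\log n)^\xi$.
\end{theorem}

\subsubsection{Outliers}
To state limit theorems we need the parameters to converge.

\begin{assumption}\label{ass:limit}
For all $i,j,l\in[r]$, the limits $\bar\mu_i=\lim_n\mu_i$ and $t_{ijl}=\lim_n\sqrt n\sum_{x}\phi_i(x)\phi_j(x)\phi_l(x)$ exist.
\end{assumption}

A non-empty set $J\subseteq[r]$ is a \emph{cluster} if, for each $n$, the $\mu_i$ with $i\in J$ have a common value $\mu_J$, and $\bar\mu_l\ne\lim_n\mu_J$ for $l\notin J$. The main case is $J=\{i\}$, with $\bar\mu_i$ different from the other limits. We denote by $\boldsymbol\lambda_J$ the multiset of the $|J|$ eigenvalues of $B$ closest to $\mu_J$. The distance from the Kesten--Stigum threshold is measured by
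\[
\eps_J=1-\rho/\mu_J^2 .
\]

\begin{theorem}[Gaussian fluctuations]\label{thm:CLT}
Suppose that Assumptions~\ref{ass:main} and~\ref{ass:limit} hold. Then, jointly over all clusters $J$ with $\lim_n\eps_J>0$,
\[
\sqrt n\,(\boldsymbol\lambda_J-\mu_J)\dconv\spec\big((Z_{ij})_{i,j\in J}\big).
\]
Here the $Z_{ij}=Z_{ji}$, with $i,j$ in the same cluster, are real, centered and jointly Gaussian, with
\begin{equation}\label{eq:cov}
\cov(Z_{ij},Z_{i'j'})=\sum_{l=1}^r\frac{\bar\mu_i\bar\mu_{i'}\bar\mu_l}{\bar\mu_i\bar\mu_{i'}-\bar\mu_l}\,\big(t_{ii'l}\,t_{jj'l}+t_{ij'l}\,t_{ji'l}\big).
\end{equation}
In particular, the outliers attached to singletons are jointly Gaussian in the limit, with covariances
$2\sum_l\bar\mu_i\bar\mu_j\bar\mu_l\,t_{ijl}^2/(\bar\mu_i\bar\mu_j-\bar\mu_l)$.
\end{theorem}

\begin{theorem}[Gaussian fluctuations, near-critical case]\label{thm:critical}
Suppose that Assumptions~\ref{ass:main} and~\ref{ass:limit} hold, that $\{1\}$ and $J$ are clusters, and that
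$n^{-1/3}(\log n)^\xi\le\eps_J\to0$. Then
\[
\sqrt{n\eps_J}\,(\boldsymbol\lambda_J-\mu_J)\dconv\spec\big((Z_{ij})_{i,j\in J}\big),
\]
where $(Z_{ij})$ is a real symmetric centered Gaussian matrix with
$\cov(Z_{ij},Z_{i'j'})=\bar\mu_1(t_{ii'1}t_{jj'1}+t_{ij'1}t_{ji'1})$.
\end{theorem}

If $P\one=\rho\one$, then $t_{ij1}=\pm\delta_{ij}$. The limit is then the spectrum of a GOE matrix with off-diagonal variance $\bar\mu_1$, whatever the other parameters are. For a singleton it is $\mathcal N(0,2\bar\mu_1)$.

\begin{remark}
The outlier lies at distance of order $\eps_J$ from the circle of radius $\sqrt\rho$ and fluctuates at the scale $(n\eps_J)^{-1/2}$. The two scales meet at $\eps_J=n^{-1/3}$. Moreover, take Example~\ref{ex:sbm} below with $\eps_{\{2\}}=n^{-1/3}(\log n)^{\xi+1}$. By Theorems~\ref{thm:bulk} and~\ref{thm:critical}, $|\lambda_2(B)|-|\mu_2|$ is then of order $n^{-1/3}(\log n)^{-(\xi+1)/2}$. Hence the exponent $1/3$ in Theorem~\ref{thm:bulk} cannot be improved under Assumption~\ref{ass:main}.
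\end{remark}

The last result covers both regimes.

\begin{theorem}[Eigenvectors]\label{thm:vector}
Suppose that Assumptions~\ref{ass:main} and~\ref{ass:limit} hold and that $\min_x\phi_1(x)\ge c/\sqrt n$. Let $\{i\}$ be a cluster with $\eps_{\{i\}}\ge n^{-1/3}(\log n)^\xi$. Then w.h.p.\ the eigenvalue of $B$ closest to $\mu_i$ is real and simple. If $\psi$ is a real eigenvector for it and $v(x)=\sum_{y\sim x}\psi(x,y)$, then
\[
\frac{(\phi_i^tv)^2}{\|v\|^2}=\frac{1+\op(1)}{N_i},\qquad N_i=\sum_{k\ge0}\mu_i^{-2k}\,\one^tP^k\phi_i^2\asymp\frac1{\eps_{\{i\}}}.
\]
If $P\one=\rho\one$, then $1/N_i=1-\rho/\mu_i^2$.
\end{theorem}

\subsection{Examples}

\begin{example}[Erd\H{o}s--R\'enyi graph]
For $G(n,d/n)$ with $d>1$ fixed, w.h.p.\ $|\lambda_2(B)|\le\sqrt d+n^{-1/3}(\log n)^\xi$, and
\[
\sqrt n\,(\lambda_1(B)-d)\dconv\mathcal N\Big(0,\frac{2d^2}{d-1}\Big).
\]
\end{example}

\begin{example}[Two communities]\label{ex:sbm}
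Split $[n]$ into two halves, and let $P_{xy}=a/n$ inside each half and $P_{xy}=b/n$ across, with $a,b>0$. Then $\mu_1=d:=(a+b)/2$ and $\mu_2=\mu:=(a-b)/2$. If $\mu^2>d$, then
\[
\sqrt n\begin{pmatrix}\lambda_1(B)-d\\ \lambda_2(B)-\mu\end{pmatrix}\dconv
\mathcal N\left(0,\begin{pmatrix}\frac{2d^2}{d-1}&\frac{2d\mu}{d-1}\\[4pt]\frac{2d\mu}{d-1}&\frac{2d\mu^2}{\mu^2-d}\end{pmatrix}\right).
\]
The same holds for independent uniform labels, since conditioning on them changes $\mu_1,\mu_2$ by $\Op(1/n)$. Thus $\lambda_1(B)\pm\lambda_2(B)$ are asymptotically normal estimators of $a$ and $b$. Their rate $n^{-1/2}$ is the one available when the labels are observed. Consistent estimators at bounded degree were given in \cite{MNS15}, and asymptotic normality was obtained in \cite{BCCZ} for degrees much larger than $\log n$.
\end{example}

\subsection{Methods and discussion}

\subsubsection*{Bulk}
The inverse of the Bethe--Hessian is formally the generating function of non-backtracking walks, also in the presence of edge weights \cite{WF}. We truncate this series, with centered weights, to a family of walks that is closed under taking prefixes. The error is then a sum over the walks that have just left the family. If its norm is less than one, the centered Bethe--Hessian is invertible. No high trace is needed.

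Two ingredients of the estimate are borrowed. The first is the removal of walks with tangles, due to Friedman \cite{Fri} and developed in \cite{Bor,BLM}. The second is the classification of walks by diagrams, in which each additional cycle costs $L^3/n$ for walks of length $L$, as in \cite{FS}. Since each of our walks has at most $\lceil\log n\rceil$ independent cycles, it is enough to exclude tangles of size $O(\log\log n)$. This allows $L$ to be almost $n^{1/3}$.

\subsubsection*{Outliers}
The $r\times r$ matrix in the fixed-point equation plays the role of the matrix $V_n$ in \cite[Section~6]{HP}. Its random part is, to leading order, a sum over self-avoiding paths. Such sums were used for community detection in \cite{Mas,HS}. We prove that they are Gaussian by bounding their cumulants. The paths of length one give the covariance found at diverging degree, and the longer paths produce the denominators in \eqref{eq:cov}.

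\subsubsection*{Open points}
\begin{itemize}
\item We lose a power of $\log n$, and we do not describe the window $\eps_J\asymp n^{-1/3}$ itself.
\item For the Erd\H{o}s--R\'enyi graph we prove only an upper bound on $|\lambda_2(B)|-\sqrt d$.
\item We do not know how far the estimators of Example~\ref{ex:sbm} are from being asymptotically efficient.
\end{itemize}

\section{Bulk analysis}\label{sec:bulk}

Throughout the proofs, Assumption~\ref{ass:main} is in force and $n$ is large. We fix a deterministic $\eps=\eps_n$ with
\[
\eps_*:=n^{-1/3}(\log n)^{\xi-1}\le\eps\le 1/4,
\]
and we set
\[
L=\lceil\eps^{-1}(\log n)^2\rceil,\qquad\theta=\rho^{-1/2},\qquad \D_\eps=\{u\in\mathbb C:\rho|u|^2\le1-\eps\}.
\]
Then $L^3/n\le8(\log n)^{9-3\xi}$. The constant $\xi$ is chosen so that each of the finitely many quantities below that are $\prec(L^3/n)^{1/2}$ tends to zero. For $k\ge2$ we have $(P^k)_{xy}\le\|Pe_x\|\rho^{k-2}\|Pe_y\|$, and therefore
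\begin{equation}\label{eq:Pk}
(P^k)_{xy}\le C\rho^k/n,\qquad k\ge1 .
\end{equation}

\subsection{Reduction to the Bethe--Hessian}
Let $\mathsf m$ be the number of edges. The Ihara--Bass formula \cite{Bass} states that, for $u^2\ne1$,
\[
\det(I-uB)=(1-u^2)^{\mathsf m}\det H(u),\qquad H(u)=I+\frac{u^2D-uA}{1-u^2}.
\]
Let $\Phi=(\phi_1,\dots,\phi_r)$ and $M={\rm Diag}(\mu_1,\dots,\mu_r)$, so that $P=\Phi M\Phi^t$. The centered Bethe--Hessian is $H_0(u)=H(u)+uP$. When it is invertible, we set
\[
G(u)=H_0(u)^{-1},\qquad V(u)=\Phi^tG(u)\Phi-I_r,
\]
and we obtain
\begin{equation}\label{eq:fixed}
\det(I-uB)=(1-u^2)^{\mathsf m}\,\det H_0(u)\,\det\big(I_r-uM-uMV(u)\big).
\end{equation}

A \emph{walk} is a sequence $\gamma=(x_0,\dots,x_k)$ in $[n]$ with $x_j\ne x_{j+1}$ and $x_j\ne x_{j+2}$. Thus walks are non-backtracking and live in the complete graph. We write $|\gamma|=k$, and we call \emph{trace} of $\gamma$ the graph $F(\gamma)$ formed by its vertices and edges. A \emph{path} is a walk of positive length with distinct vertices. For $x\ne y$ let $w_{xy}=A_{xy}-P_{xy}$, and let $w(\gamma)=\prod_{j<k}w_{x_jx_{j+1}}$. Define
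\[
S(u)=\sum_{\gamma\text{ path},\ |\gamma|\le L}u^{|\gamma|}w(\gamma)\,e_{x_0}e_{x_k}^t,\qquad T(u)=\Phi^tS(u)\Phi .
\]
All our theorems follow from the next proposition.

\begin{proposition}\label{prop:main}
There is an event $\Omega$, with $\p(\Omega)\to1$, on which $H_0(u)$ is invertible for every $u\in\D_{2\eps}$. Moreover, uniformly in $u\in\D_{2\eps}$ and $i\in[r]$,
\begin{align}
\E\big[\one_\Omega\|V(u)\|\big]&\le C(n\eps)^{-1/2},&
\E\big[\one_\Omega\|V(u)-T(u)\|\big]&=o\big((n\eps)^{-1/2}\big),\label{eq:V}\\
\E\big[\one_\Omega\|G(u)\phi_i\|\big]&\le C\eps^{-1/2},&
\E\big[\one_\Omega\|G(u)\phi_i-\phi_i-S(u)\phi_i\|\big]&=o(\eps^{-1/2}).\label{eq:G}
\end{align}
\end{proposition}

\subsection{An approximate inverse}
For a connected graph $F$, let $\beta(F)=|E(F)|-|V(F)|+1$ be its number of independent cycles. Set
\[
h=\lceil\log n\rceil,\qquad g=\lceil3\log\log n/\log(1/\theta)\rceil\le C\log\log n .
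\]

\begin{definition}
A \emph{tangle} is a connected graph $F$ with at most $3g$ edges and $\beta(F)\ge2$. A walk $\gamma$ is \emph{tame} if $|\gamma|\le L$, $\beta(F(\gamma))\le h$, and $F(\gamma)$ contains no tangle. We denote by $\W$ the set of tame walks, including those of length zero. We denote by $\partial\W$ the set of walks $\gamma\notin\W$ such that $\gamma^-\in\W$, where $\gamma^-$ is $\gamma$ without its last step.
\end{definition}

The set $\W$ is finite, it is closed under reversal and under taking prefixes, and it contains all paths of length at most $L$. A walk $\gamma\in\partial\W$ is called \emph{long} if $|\gamma|=L+1$. Otherwise it is called \emph{rich} if $\beta(F(\gamma))=h+1$, and \emph{tangled} in the remaining case, where $F(\gamma)$ contains a tangle. In the last two cases, the final step traverses a new edge and arrives at a vertex visited before. Indeed, attaching a leaf creates neither a cycle nor a tangle. Consequently,
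\begin{equation}\label{eq:end}
\text{a rich or tangled walk ends at its starting vertex, or at a vertex of degree}\ge3\text{ in its trace.}
\end{equation}
We define the symmetric matrix
\[
\Gamma(u)=\sum_{\gamma\in\W}u^{|\gamma|}w(\gamma)\,e_{x_0}e_{x_k}^t=I+S(u)+\Gamma^\circ(u),
\]
where $\Gamma^\circ$ collects the walks whose trace contains a cycle. Let
\[
R(u)=I-\Gamma(u)H_0(u).
\]
For $f\in\R^n$ and $y\ne z$, we also set
\[
Y_{yz}(u;f)=\sum_{\substack{\gamma\in\partial\W\\ \text{with last step }(y,z)}}f(x_0)\,u^{|\gamma|}w(\gamma^-),\qquad
Q(u;f)=\sum_{y\ne z}|w_{yz}|\,|Y_{yz}(u;f)|^2 .
\]

\begin{lemma}\label{lem:inverse}
Let $\Delta=1+\max_xD_{xx}$. For $|u|\le\theta$ and $f\in\R^n$,
\[
\|f^tR(u)\|^2\le C\Delta^2\big(Q(u;f)+n^{-2}\|\Gamma(u)f\|^2\big).
\]
\end{lemma}

\begin{proof}
Put $\alpha_{xy}=uw_{xy}$, so that $|\alpha_{xy}|\le\theta\le1-c$, and put
$b_{xy}=(e_y-\alpha_{xy}e_x)/(1-\alpha_{xy}^2)$. Define the weighted Bethe--Hessian $\widetilde H$ by its rows:
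\begin{equation}\label{eq:row0}
e_x^t\widetilde H=e_x^t-\sum_{y\ne x}\alpha_{xy}b_{xy}^t .
\end{equation}
Its off-diagonal entries are $-\alpha_{xy}/(1-\alpha_{xy}^2)$, and its diagonal entries are $1+\sum_{y\ne x}\alpha_{xy}^2/(1-\alpha_{xy}^2)$. The entry $(x,y)$ of the symmetric matrix $\widetilde H-H_0$ is therefore $O(1/n)$ if $A_{xy}=1$, it is $O(n^{-3})$ if $x\ne y$ and $A_{xy}=0$, and it is $O(\Delta/n)$ if $x=y$. Summing over a row gives
\begin{equation}\label{eq:HH}
\|\widetilde H-H_0\|\le C\Delta/n .
\end{equation}
Since $b_{xy}+\alpha_{xy}b_{yx}=e_y$, equation \eqref{eq:row0} at $y$ can be written, for any $x\ne y$, as
\begin{equation}\label{eq:row1}
e_y^t\widetilde H=b_{xy}^t-\sum_{z\ne x,y}\alpha_{yz}b_{yz}^t .
\end{equation}
We expand $\Gamma\widetilde H$ using \eqref{eq:row0} for the walks of length zero, and \eqref{eq:row1} for the walks with last step $(x,y)$. Each tame walk of positive length appears once with each sign, and each walk of $\partial\W$ appears once with a minus sign. Hence
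\[
f^t(I-\Gamma\widetilde H)=\sum_{y\ne z}Y_{yz}(u;f)\,w_{yz}\,b_{yz}^t .
\]
Since $\sum_z|w_{yz}|\le C\Delta$, every $v\in\mathbb C^n$ satisfies $\sum_{y\ne z}|w_{yz}||b_{yz}^tv|^2\le C\Delta\|v\|^2$. By Cauchy--Schwarz, $\|f^t(I-\Gamma\widetilde H)\|^2\le C\Delta\,Q(u;f)$. We conclude by \eqref{eq:HH} and the symmetry of $\Gamma$.
\end{proof}

\subsection{Counting walks}
Let $U$ be a connected graph with at least one edge, and mark a non-empty set of its vertices. Let $\K$ be the set of vertices that are marked or have degree different from $2$. The edges of $U$ split into \emph{chains}, namely simple paths or cycles with ends in $\K$ and with interior vertices outside $\K$. A walk in $U$ with both endpoints in $\K$ is a concatenation of chains. Let $\chi=|E(U)|-|V(U)|\ge-1$ be the \emph{excess} of $U$, and let $s$ be the number of chains. From $s=|\K|+\chi$ and $\sum_{v\in\K}(\deg v-2)=2\chi$ we get
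\begin{equation}\label{eq:chains}
s=3\chi+\sum_{v\in\K}(3-\deg v).
\end{equation}
For a walk $\gamma$, let $\rep(\gamma)$ be the number of steps that traverse an edge for the third or a later time, regardless of the orientation.

\begin{lemma}\label{lem:walks}
Given a connected graph $F$ and two vertices $x,y$, the sum of $\theta^{\rep(\gamma)}$ over the tame walks from $x$ to $y$ with trace $F$ is at most $(\log n)^{13(\beta(F)+1)}$.
\end{lemma}

\begin{proof}
We can assume that such a walk exists and has positive length. Mark $x$ and $y$. No other vertex is a leaf, so by \eqref{eq:chains} the number of chains is $s\le3\beta(F)+1\le3h+1$.

Cut the sequence of chains of $\gamma$ into consecutive blocks, closing a block as soon as its length is at least $g$. The last block may be shorter. Each block consists of an initial part of length less than $g$, followed by a final chain.

Between two given vertices of $F$ there are at most two walks of a given length less than $g$. Indeed, three such walks would span a connected graph with fewer than $3g$ edges, hence with at most one cycle. In such a graph, a walk with given endpoints and length is determined by the direction in which it runs along the cycle. Given its first vertex, a block is therefore determined by its final oriented chain, the length of its initial part, and one binary choice. This leaves at most $N=4sg\le(\log n)^2$ possibilities.

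At most $2s$ blocks contain the first or the second traversal of some chain. Every other block, except possibly the last one, contributes at least $g$ to $\rep(\gamma)$. As $N\theta^g\le1/2$, summing over the number $p$ of blocks gives the bound
\[
\sum_{p\ge1}N^p\,\theta^{g(p-2s-1)_+}\le(2s+2)N^{2s+1}\le(\log n)^{13(\beta(F)+1)} .\qedhere
\]
\end{proof}

Let $\gamma_1,\dots,\gamma_m$ be walks, and let $U$ be the union of their traces. By independence, $\E\prod_jw(\gamma_j)=0$ if some edge is traversed exactly once in total. In all cases
\begin{equation}\label{eq:moment}
\Big|\E\prod_jw(\gamma_j)\Big|\le\prod_{e\in E(U)}P_e ,
\end{equation}
because $|\E w_e^k|\le P_e$ for all $k\ge1$.

\begin{definition}
An \emph{$m$-configuration} is an $m$-tuple of walks of positive length in $\W\cup\partial\W$ such that $U$ is connected and each edge of $U$ is traversed at least twice in total. Its \emph{weight} is
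$\theta^{|\gamma_1|+\dots+|\gamma_m|}\prod_{e\in E(U)}P_e$.
Its \emph{defect} is $\tau=2n_1+n_2$. Here $n_1$ is the number of leaves of $U$, and $n_2$ is the number of vertices of degree $2$ that are an endpoint of one of the walks.
\end{definition}

A walk can visit a leaf only at its start or at its end. Hence each leaf carries at least two of the $2m$ endpoints, and
\begin{equation}\label{eq:tau}
\tau\le\#\{\text{endpoints located at vertices of degree}\le2\}\le2m .
\end{equation}

\begin{lemma}\label{lem:config}
Let $\chi_0\ge-1$ and $0\le t\le2m$.
\begin{enumerate}
\item[(i)] For $m\le2$, the total weight of the $m$-configurations with excess $\chi\ge\chi_0$ and defect $\tau\le t$ is at most
\begin{equation}\label{eq:config}
2\Lambda^2L^t\big(\Lambda L^3/n\big)^{\chi_0},\qquad\text{for some }\Lambda\prec1 .
\end{equation}
\item[(ii)] If we also require that $U$ contains a tangle, the bound in (i) holds with $L^{t-3}$ in place of $L^t$.
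\item[(iii)] For any fixed $m$, the bound \eqref{eq:config} holds with a constant $\Lambda=C_m$ for the configurations made of paths.
\end{enumerate}
\end{lemma}

\begin{proof}
We fix $\chi$ and bound the total weight by $\Lambda^{\chi+2}n^{-\chi}L^{3\chi+t}$, with an extra factor $L^{-3}$ in case (ii). Summing the geometric series then gives the claims. Mark the endpoints of the walks. By \eqref{eq:chains}, $U$ has $s\le3\chi+t\le C_m(\chi+2)$ chains, and $|\K|\le s+1$. We fix $s$ as well, at a cost that can be absorbed in $\Lambda^{\chi+2}$.

\emph{Shape.} Replacing each chain by an edge gives a multigraph with $s$ edges on at most $s+1$ vertices. There are at most $\binom{(s+1)^2+s}{s}\le(Cs)^s$ such multigraphs. The lengths of the chains are positive integers with sum at most $m(L+1)$, so they can be chosen in at most $\binom{m(L+1)}{s}\le(C_mL/s)^s$ ways. There are thus at most $(C_mL)^s$ shapes.

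In case (ii), $U$ contains a tangle $F_0$ with $\beta(F_0)=2$ and minimal degree at least $2$. It is a union of $s_0=|\K\cap V(F_0)|+1\le3g$ chains. By \eqref{eq:chains}, the number of the remaining chains is
\[
s'=s-s_0=3\chi-1+\sum_{v\in\K\setminus V(F_0)}(3-\deg v)-\sum_{v\in V(F_0)}(\deg v-2)\le3\chi+t-3 ,
\]
because the last sum is at least $2$. We choose the chains of $F_0$ in at most $2^s$ ways and their lengths in at most $(3g)^{s_0}$ ways. The other lengths can be chosen in at most $(CL/s')^{s'}$ ways, which is read as $1$ if $s'=0$. Since $(s/s')^{s'}\le e^{s_0}$ and $s^{s_0}\le s_0!\,e^s\le(3eg)^s$, there are at most $(Cg^2)^sL^{s'}$ shapes.

\emph{Labels.} Given the shape, we sum $\prod_{e}P_e$ over all labellings of the vertices, dropping injectivity. We first sum over the interior vertices of each chain and use \eqref{eq:Pk}. This gives at most
\[
n^{|\K|}(C/n)^s\rho^{|E(U)|}=C^sn^{-\chi}\theta^{-2|E(U)|}.
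\]

\emph{Walks.} Each edge is traversed at least twice, so $\sum_j|\gamma_j|-2|E(U)|\ge\sum_j\rep(\gamma_j)$. It remains to bound, for given $U$ and $\K$, the sum of $\theta^{\rep(\gamma)}$ over the admissible walks $\gamma$ in $U$ with endpoints in $\K$, and to raise this bound to the power $m$. There are at most $(s+1)^2$ choices for the endpoints and $2^s$ choices for the trace. A path is determined by these data, which proves (iii). For $\gamma\in\W$ we apply Lemma~\ref{lem:walks}, noting that $\beta(F(\gamma))\le\chi+1$. For $\gamma\in\partial\W$ we choose the last step in at most $2s$ ways, and we decide whether its edge belongs to $F(\gamma^-)$. This determines the trace and the endpoints of $\gamma^-$. We then apply Lemma~\ref{lem:walks} to $\gamma^-$, using $\rep(\gamma)\ge\rep(\gamma^-)$.

Multiplying the three bounds proves (i) and (ii).
\end{proof}

\subsection{Second moment bounds}

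\begin{lemma}\label{lem:second}
Uniformly in $u\in\D_\eps$ and $i,j\in[r]$, the following bounds hold.
\begin{enumerate}
\item[(i)] $\E\|S\|_F^2\le Cn/\eps$, \ $\E\|S\phi_i\|^2\le C/\eps$, \ $\E|T_{ij}|^2\le C/(n\eps)$.
\item[(ii)] $\E\|\Gamma^\circ\|_F^2\prec L^4$, \ $\E\|\Gamma^\circ\phi_i\|^2\prec L^4/n$, \ $\E|\phi_i^t\Gamma^\circ\phi_j|^2\prec L^4/n^2$.
\item[(iii)] $\sum_x\E\,Q(u;e_x)\prec L^2/n$, \ $\E\,Q(u;\phi_i)\prec L^2/n^2$.
\end{enumerate}
In particular, $\E\|\Gamma\|_F^2\le Cn/\eps$ and $\E\|\Gamma\phi_i\|^2\le C/\eps$.
\end{lemma}

\begin{proof}
Recall that each factor $\phi_i(x)$ is $O(n^{-1/2})$ and that $|u|\le\theta$.

(i) For two paths, $\E[w(\gamma)w(\gamma')]=0$ unless $\gamma'$ is $\gamma$ or its reversal. The claims follow from $\sum_{k\ge1}|u|^{2k}\one^tP^k\one\le n/\eps$.

(ii) In the first two quantities, the two walks have the same starting vertex. The non-zero terms are thus $2$-configurations with $\chi\ge0$ and $\tau\le4$, whose total weight is $\prec L^4$ by Lemma~\ref{lem:config}(i). In the third quantity, the two traces can also be disjoint. Each walk is then a $1$-configuration with $\chi\ge0$ and $\tau\le2$, and these pairs have total weight $\prec(L^2)^2$.

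(iii) Split $Y_{yz}$ according to the three types of walks in $\partial\W$. This costs a factor $3$ in $Q$. Expanding the squares, we get pairs $\gamma,\gamma'$ of the same type and with the same last step $(y,z)$. The expectation $\E[|w_{yz}|w(\gamma^-)w(\gamma'^-)]$ vanishes unless $(\gamma,\gamma')$ is a $2$-configuration. Since $\E|w_{yz}|\le2P_{yz}$, it is at most $2\prod_{e\in E(U)}P_e$ in absolute value. The two quantities in (iii) are therefore bounded by $C\Sigma$ and $C\Sigma/n$, where $\Sigma$ is the sum of $|u|^{|\gamma|+|\gamma'|}\prod_eP_e$ over these configurations. We show that $\Sigma\prec L^2/n$.

For long pairs, $|u|^{2L+2}\le e^{-(\log n)^2}\theta^{2L+2}$. Lemma~\ref{lem:config}(i), with $\chi_0=-1$ and $t=4$, shows that their contribution is $\prec nLe^{-(\log n)^2}$.

For rich or tangled pairs we have $\tau\le2$. If $\deg z\ge3$ in $U$, this follows from \eqref{eq:tau}. Otherwise, by \eqref{eq:end}, all four endpoints coincide with $z$, so that $\tau\le2$ again. Rich pairs have $\chi\ge h$. They contribute at most $2\Lambda^2L^2(\Lambda L^3/n)^h$, which is smaller than any power of $1/n$ because $\Lambda L^3/n\to0$. Tangled pairs have $\chi\ge1$, and by Lemma~\ref{lem:config}(ii) they contribute $\prec L^{-1}\cdot L^3/n$.

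The last assertion follows from (i), (ii) and $L^4/n\prec\eps^{-1}L^3/n$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:main}]
Let $\Psi(u)=\sum_xQ(u;e_x)+n^{-2}\|\Gamma(u)\|_F^2$. Summing Lemma~\ref{lem:inverse} over $f=e_x$ gives $\|R(u)\|^2\le C\Delta^2\Psi(u)$. By Lemma~\ref{lem:second}, $\E\Psi(u)\prec L^2/n$ on $\D_\eps$. The function $\Psi$ is subharmonic, being a non-negative combination of squared moduli of polynomials. By the Poisson formula, its supremum on $\D_{2\eps}$ is at most $C/\eps$ times its average on $\partial\D_\eps$. Hence $\E\sup_{\D_{2\eps}}\Psi\prec L^3/n$. By the Chernoff bound, $\Delta\le\log n$ w.h.p. Markov's inequality then shows that the event
\[
\Omega=\Big\{\Delta\le\log n,\ \ \sup_{u\in\D_{2\eps}}\|R(u)\|\le1/\log n\Big\}
\]
holds w.h.p.

On $\Omega$, for $u\in\D_{2\eps}$, the matrix $\Gamma H_0=I-R$ is invertible. So is $H_0$, and
\[
G=(I-R)^{-1}\Gamma=\Gamma+RG .
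\]
It follows that $\|G\phi_i\|\le2\|\Gamma\phi_i\|$ and $\|G\phi_i-\Gamma\phi_i\|\le2\|\Gamma\phi_i\|/\log n$. Since $\E\|\Gamma^\circ\phi_i\|\prec\eps^{-1/2}(L^3/n)^{1/2}$, this proves \eqref{eq:G}. Next,
\[
V_{ij}-T_{ij}=\phi_i^t\Gamma^\circ\phi_j+\phi_i^tRG\phi_j .
\]
By Lemmas~\ref{lem:inverse} and~\ref{lem:second}, $\E[\one_\Omega\|\phi_i^tR\|^2]\prec L^2/n^2$ and $\E[\one_\Omega\|G\phi_j\|^2]\le CL$. By Cauchy--Schwarz and Lemma~\ref{lem:second}(ii),
\[
\E\big[\one_\Omega|V_{ij}-T_{ij}|\big]\prec L^2/n\prec(n\eps)^{-1/2}(L^3/n)^{1/2}.
\]
Together with Lemma~\ref{lem:second}(i), this proves \eqref{eq:V}.
\end{proof}

\subsection{Proof of the bulk result}

\begin{proof}[Proof of Theorem~\ref{thm:bulk}]
Take $\eps=\eps_*$ and a large constant $K$. Call a deterministic $\ell\in[\sqrt\rho+K\eps,2\rho]$ \emph{admissible} if $|\ell-|\mu_i||\ge\eps$ for all $i\in[r]$. We claim that, for admissible $\ell$, w.h.p.
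\begin{equation}\label{eq:count}
\#\{i:|\lambda_i(B)|>\ell\}=\#\{i:|\mu_i|>\ell\}.
\end{equation}
For small $c$, the annulus $\mathcal A=\{u:||u|-1/\ell|\le c\eps\}$ is contained in $\D_{2\eps}$. On $\mathcal A$ we have $|1-u\mu_i|\ge c(\eps+|\arg(u\mu_i)|)$ whenever $\mu_i\ne0$, with the argument in $(-\pi,\pi]$. Therefore
\[
\int_{\mathcal A}\|(I_r-uM)^{-1}\|\,d^2u\le C\eps\log n .
\]
On $\Omega$, the matrix $X(u)=(I_r-uM)^{-1}uMV(u)$ is holomorphic in the interior of $\mathcal A$. By the mean value property on disks of radius $c\eps$, and by \eqref{eq:V},
\[
\E\Big[\one_\Omega\sup_{|u|=1/\ell}\|X(u)\|\Big]\le C\eps^{-2}\cdot\eps\log n\cdot(n\eps)^{-1/2}\prec(L^3/n)^{1/2}.
\]
So w.h.p.\ none of the functions $\det(I_r-uM-tuMV(u))$, $t\in[0,1]$, vanishes on the circle $|u|=1/\ell$. By the argument principle they all have the same number of zeros inside it. Comparing $t=0$ with $t=1$ and using \eqref{eq:fixed} proves \eqref{eq:count}.

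Every subinterval of $[\sqrt\rho+K\eps,2\rho]$ of length $(2r+1)\eps$ contains an admissible point. Fix $i\le r+1$, and put $m_i=\max\{|\mu_i|,\sqrt\rho\}$ and $K'=K+2r+1$. Applying \eqref{eq:count} with $\ell\in[m_i+K\eps,m_i+K'\eps]$ gives $|\lambda_i(B)|\le m_i+K'\eps$. If $m_i>\sqrt\rho+2K'\eps$, applying it with $\ell\in[m_i-K'\eps,m_i-K\eps]$ gives $|\lambda_i(B)|\ge m_i-K'\eps$. In all cases the quantity in the theorem is at most $2K'\eps_*\le n^{-1/3}(\log n)^\xi$. The case $i>r+1$ follows from the case $i=r+1$.
\end{proof}

\section{Analysis of outliers}\label{sec:outliers}

In this section Assumption~\ref{ass:limit} is also in force. We consider a cluster $J$ and a parameter $\eps\in[\eps_*,\eps_J/4]$. We write
\[
\mu=\mu_J,\qquad\sigma=(n\eps)^{-1/2},
\]
and we note that $\sigma=o(\eps)$.

\subsection{Existence of the outliers}
Let $\mathcal B=\{\lambda\in\mathbb C:|\lambda-\mu|\le c\eps\}$. We choose $c$ so small that $1/\lambda\in\D_{2\eps}$ whenever $|\lambda-\mu|\le2c\eps$, and that the $\mu_l$ with $l\notin J$ are at distance bounded below from $\mathcal B$.

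\begin{proposition}\label{prop:outlier}
W.h.p.\ $B$ has exactly $|J|$ eigenvalues in $\mathcal B$. The matching distance between $\boldsymbol\lambda_J-\mu$ and $\spec\big(\mu\,T_{JJ}(1/\mu)\big)$ is $\op(\sigma)$, where $T_{JJ}=(T_{ij})_{i,j\in J}$.
\end{proposition}

\begin{proof}
We work on $\Omega$ and set $W(\lambda)=V(1/\lambda)$. By \eqref{eq:fixed}, the eigenvalues of $B$ in $\mathcal B$ are, with multiplicities, the zeros of
\[
p(\lambda)=\det\big(\lambda I_r-M-MW(\lambda)\big).
\]
By \eqref{eq:V}, the mean value property and Cauchy's estimate,
\begin{equation}\label{eq:W}
\sup_{\mathcal B}\|W\|=\Op(\sigma),\qquad\sup_{\mathcal B}\|W'\|=\Op(\sigma/\eps).
\end{equation}
As $M$ is diagonal, a zero $\lambda\in\mathcal B$ of $p$ satisfies $\min_l|\lambda-\mu_l|\le\rho\|W(\lambda)\|$. Hence all these zeros lie within distance $\Op(\sigma)$ of $\mu$.

Write $\lambda=\mu+\sigma\zeta$. By \eqref{eq:W} and \eqref{eq:V}, $W(\lambda)=T(1/\mu)+\op(\sigma)$, uniformly for $\zeta$ in compact sets. Divide the rows of $\lambda I_r-M-MW(\lambda)$ indexed by $J$ by $\sigma$. These rows become $\Op(1)$, while the row $l\notin J$ equals $(\mu-\mu_l)e_l^t+\op(1)$. Thus, uniformly on compact sets,
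\[
\sigma^{-|J|}p(\mu+\sigma\zeta)=\prod_{l\notin J}(\mu-\mu_l)\cdot\det\big(\zeta I-\sigma^{-1}\mu\,T_{JJ}(1/\mu)\big)+\op(1).
\]
The product is bounded away from zero. The determinant is a monic polynomial of degree $|J|$, with tight coefficients by Lemma~\ref{lem:second}(i). Rouch\'e's theorem gives both claims.
\end{proof}

\subsection{Fluctuations}
We start with the covariances. For $f,f'\in\R^n$ and $k\ge1$,
\begin{equation}\label{eq:paths}
\sum_{\gamma\text{ path},\ |\gamma|=k}f(x_0)f'(x_k)\,\E[w(\gamma)^2]=f^tP^kf'+O\big(k^2\rho^k\|f\|_\infty\|f'\|_\infty\big).
\end{equation}
Indeed, $\E[w(\gamma)^2]=(1+O(k/n))\prod_jP_{x_jx_{j+1}}$ and $\one^tP^k\one\le n\rho^k$. Moreover, by \eqref{eq:Pk}, the sequences $(x_0,\dots,x_k)$ with a coincidence at two given positions contribute at most $C\rho^k$ to $\one^tP^k\one$.

\begin{lemma}\label{lem:cov}
For real $u,u'\in\D_\eps$,
\[
n\,\E\big[T_{ij}(u)T_{i'j'}(u')\big]=\sum_{l=1}^r\frac{uu'\mu_l}{1-uu'\mu_l}\big(t_{ii'l}\,t_{jj'l}+t_{ij'l}\,t_{ji'l}+o(1)\big)+o(1).
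\]
\end{lemma}

\begin{proof}
A path is correlated only with itself and with its reversal. By \eqref{eq:paths}, the expectation equals
\[
\sum_{k=1}^L(uu')^k\Big[(\phi_i\phi_{i'})^tP^k(\phi_j\phi_{j'})+(\phi_i\phi_{j'})^tP^k(\phi_j\phi_{i'})\Big]+O(L^3/n^2).
\]
Insert $P^k=\sum_l\mu_l^k\phi_l\phi_l^t$ and sum the geometric series. The terms with $k>L$ are $O(\eps^{-1}e^{-(\log n)^2})$ in total.
\end{proof}

\begin{lemma}\label{lem:cumulants}
Let $X$ be a linear combination, with a bounded number of bounded real coefficients, of variables $\sqrt{n\eps}\,T_{ij}(u)$ with real $u\in\D_\eps$. Then $\E X=0$, and for each fixed $m\ge3$ the $m$-th cumulant of $X$ tends to zero.
\end{lemma}

\begin{proof}
We have $X=\sum_\gamma a(\gamma)w(\gamma)$, where $\gamma$ runs over the paths of length at most $L$ and $|a(\gamma)|\le C\sqrt{\eps/n}\,\theta^{|\gamma|}$. The joint cumulant of $w(\gamma_1),\dots,w(\gamma_m)$ is a linear combination of products of joint moments, indexed by the partitions of $[m]$. It vanishes if $U$ is disconnected, by independence. It also vanishes if some edge is traversed exactly once. Otherwise, by \eqref{eq:moment}, it is at most $C_m\prod_{e\in E(U)}P_e$ in absolute value. We apply Lemma~\ref{lem:config}(iii) with $\chi_0=-1$ and $t=2m$. Since $\eps L\le2(\log n)^2$, the $m$-th cumulant of $X$ is bounded by
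\[
C_m\Big(\frac\eps n\Big)^{m/2}L^{2m}\,\frac n{L^3}\le C_m(\log n)^m\Big(\frac{L^3}{n}\Big)^{m/2-1}\le C_m\Big(\frac{(\log n)^6L^3}{n}\Big)^{m/2-1},
\]
where we used $m\le6(m/2-1)$. The right-hand side tends to zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:CLT}]
Take a constant $\eps$ smaller than $\lim_n\eps_J/4$ for all the clusters involved. By Lemma~\ref{lem:cov}, the covariances of the variables $\sqrt n\,\mu_JT_{ij}(1/\mu_J)$, $i,j\in J$, converge to \eqref{eq:cov}. By Lemma~\ref{lem:cumulants}, the method of moments and the Cram\'er--Wold device, these variables converge jointly to $(Z_{ij})$. We conclude by Proposition~\ref{prop:outlier} and the continuity of the spectrum.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:critical}]
Take $\eps=\eps_J/4$. By Lemma~\ref{lem:cov}, the covariances of the variables $\sqrt{n\eps_J}\,\mu\,T_{ij}(1/\mu)$ are
\[
\sum_{l=1}^r\frac{\eps_J\,\mu^2\mu_l}{\mu^2-\mu_l}\big(t_{ii'l}\,t_{jj'l}+t_{ij'l}\,t_{ji'l}+o(1)\big)+o(1).
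\]
For $l=1$ the fraction equals $\rho$. For $l\ge2$ it tends to zero, because $\mu^2\to\bar\mu_1>\bar\mu_l$. We conclude as in the previous proof.
\end{proof}

\subsection{Eigenvectors}

\begin{proof}[Proof of Theorem~\ref{thm:vector}]
Take $J=\{i\}$ and $\eps=\eps_J/4$. By Proposition~\ref{prop:outlier}, w.h.p.\ $\mathcal B$ contains a single eigenvalue $\lambda=\mu+\Op(\sigma)$ of $B$. It is simple, and it is real because $B$ is real.

The eigenvalue equations at $(x,y)$ and $(y,x)$ give $(\lambda^2-1)\psi(x,y)=\lambda v(y)-v(x)$. Thus $v\ne0$, and summing over $y\sim x$ gives $H(1/\lambda)v=0$. On $\Omega$ this means that
\[
v=G(1/\lambda)\Phi q,\qquad\text{where }q=\lambda^{-1}M\Phi^tv\ne0,\qquad\text{and}\qquad(\lambda I_r-M)q=MW(\lambda)q .
\]
By \eqref{eq:W}, $|q_l|=\Op(\sigma)\|q\|$ for $l\ne i$, so we can normalize $q_i=1$. Then
\begin{equation}\label{eq:overlap}
\phi_i^tv=\big((I_r+W(\lambda))q\big)_i=1+\op(1).
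\end{equation}
Arguing as for \eqref{eq:W}, the first bound in \eqref{eq:G} shows that each function $z\mapsto G(1/z)\phi_l$ is $\Op(\eps^{-1/2})$ on $\mathcal B$, with derivative $\Op(\eps^{-3/2})$. Since $\sigma=o(\eps)$, we get $\|v-G(1/\mu)\phi_i\|=\op(\eps^{-1/2})$. By the second bound in \eqref{eq:G},
\begin{equation}\label{eq:v}
\|v-\phi_i-S(1/\mu)\phi_i\|=\op(\eps^{-1/2}).
\end{equation}

Now $\|\phi_i+S(1/\mu)\phi_i\|^2=1+2T_{ii}(1/\mu)+X$, where $X=\|S(1/\mu)\phi_i\|^2$ and $T_{ii}(1/\mu)=\op(1)$. By \eqref{eq:paths},
\[
1+\E X=\sum_{k=0}^L\mu^{-2k}\,\one^tP^k\phi_i^2+O(L^3/n)=N_i+o(1).
\]
The variable $X$ is a sum over pairs of paths with a common starting vertex. The covariance of two such terms vanishes unless the four paths form a $4$-configuration. By \eqref{eq:moment} and Lemma~\ref{lem:config}(iii), with $\chi_0=-1$ and $t=8$,
\[
\var X\le Cn^{-2}L^8\cdot n/L^3=CL^5/n=o(\eps^{-2}).
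\]
Finally, the entries of $\sqrt n\,\phi_1$ are bounded above and below, and $P^k\phi_1=\rho^k\phi_1$. Hence all the entries of $P^k\one$ are of order $\rho^k$, and $N_i\asymp\sum_k(\rho/\mu^2)^k=1/\eps_J$, with equality if $P\one=\rho\one$. By \eqref{eq:v} and Chebyshev's inequality, $\|v\|^2=(1+\op(1))N_i$. Together with \eqref{eq:overlap}, this proves the theorem.
\end{proof}

\end{document}
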